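\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\PP}{\mathbf P}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\nb}{\bar n}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[The Anderson model on deterministic expanders]{Gaussian eigenfunctions and GOE statistics for the Anderson model on deterministic expanders}
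\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Anderson model on an arbitrary convergent sequence of bounded-degree expanders, with a single-site density that dominates a multiple of the Cauchy density. We prove a local law down to the optimal scale $1/N$. At every energy in the absolutely continuous phase of the limiting operator, we show that individual eigenfunctions converge to independent Gaussian waves and that the eigenvalues have GOE statistics. In particular, no part of this phase is non-ergodic. The graphs are deterministic and need not be tree-like, and the disorder need not be weak.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and discussion}
The Anderson model on a graph is the sum of the adjacency matrix and an i.i.d.\ diagonal potential. On the regular tree it has absolutely continuous (AC) spectrum at weak disorder \cite{Klein}, and the AC region has been followed far beyond the perturbative regime \cite{AW,AL}. Suppose that expanders with $N$ vertices converge to an infinite graph. At an energy in the AC spectrum of the limit, one expects:
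\begin{itemize}
\item \emph{ergodicity:} the mass of an eigenfunction is carried by entries of size $N^{-1/2}$,
\item \emph{random waves:} an eigenfunction looks locally like a Gaussian field \cite{Berry},
\item \emph{universality:} the eigenvalues have the local statistics of the Gaussian orthogonal ensemble (GOE) \cite{BGS,MF}.
\end{itemize}
Even the first point has been disputed. A non-ergodic extended phase was proposed in \cite{DAKS} and contested in \cite{TMS}.

For \emph{deterministic} graphs, Anantharaman and Sabri \cite{AS,AS2} proved quantum ergodicity on tree-like expanders at weak disorder. See \cite{BLS} for a related result on Schreier graphs. Quantum ergodicity tests most eigenfunctions against one macroscopic set, so it allows each eigenfunction to live on its own set of $o(N)$ vertices. The ergodicity question is explicitly left open in \cite[Section 1.3]{AS}.

More is known for \emph{random} regular graphs. Without a potential, there are Gaussian waves \cite{BS}, a local law \cite{HY} and bulk universality \cite{HHW,O1}. With a potential, \cite{LL} locates a mobility edge at large degree. The work closest to ours is \cite{O2}, which obtains Gaussian eigenvector entries and GOE statistics for weak uniform disorder inside the unperturbed band. These proofs of Gaussianity and universality count graphs or switch edges, which cannot be done on a given graph.

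Here we prove all three statements on every convergent sequence of expanders and throughout the AC phase. The price is a condition on the tails of the potential.

\subsection{Main results}
Let $\GG_N$ be a deterministic graph with vertex set $V_N$, $|V_N|=N$, and adjacency matrix $\cA$. Let $(\omega_x)$ be i.i.d.\ with density $\rho$, and put
\[
H_N=\cA+\omega,\qquad g(z)=(H_N-z)^{-1},\qquad \av{f}=\frac1N\sum_{x\in V_N}f_x .
\]
We use the following assumptions.

\medskip
\textbf{(POT)} There are $a,c,C>0$ with $c(1+v^2)^{-1}\le\rho(v)\le C$ and $\int|v|^a\rho(v)\,dv<\infty$.

\medskip
\textbf{(EXP)} The degrees are at most $D$, and there is $\beta>0$ such that $\sum_{\{x,y\}\text{ edge}}|f_x-f_y|^2\ge\beta\sum_x|f_x-\av f|^2$ for all $N$ and $f$.

\medskip
\textbf{(BS)} $\GG_N$ converges in the Benjamini--Schramm sense to a random rooted graph $(\GG,o)$.

\medskip
Condition \textbf{(POT)} holds for Cauchy disorder of any strength (the Lloyd model). Condition \textbf{(BS)} always holds along a subsequence. We write $\cG(z)$ for the Green function of $\cA+\omega$ on $\GG$.

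\begin{thm}\label{t1}
Assume \emph{\textbf{(POT)}} and \emph{\textbf{(EXP)}}. For all $\delta,\Lambda,R_0>0$ there is $K$ such that, for all $N$,
\[
\frac1N\sum_{\dist(x,y)\le R_0}\E\min\big(1,|g_{xy}(z)-g_{xy}(z')|\big)\le\delta
\]
whenever $|z|,|z'|\le\Lambda$, $\ \Im z,\Im z'\ge K/N$ and $|z-z'|\le1/K$.

If \emph{\textbf{(BS)}} also holds, the entries of $\cG(z)$ extend continuously in probability to $\Im z\ge0$. The set
\[
\Sigma=\{E\in\R:\ \PP(\Im\cG_{oo}(E)>0)>0\}
\]
is open, and $\Im\cG_{oo}(E)>0$ almost surely for each $E\in\Sigma$.
\end{thm}

The set $\Sigma$ is an essential support of the AC spectrum of the limit, and we call it the AC phase. For $E\in\Sigma$, the density of states is $\varrho(E)=\pi^{-1}\E\Im\cG_{oo}(E)\in(0,\infty)$.

\begin{thm}\label{t2}
Assume \emph{\textbf{(POT)}}, \emph{\textbf{(EXP)}} and \emph{\textbf{(BS)}}, and fix $E\in\Sigma$ and $m\ge1$. Let $\psi_1,\dots,\psi_m$ be real orthogonal eigenfunctions of $H_N$ for the $m$ eigenvalues closest to $E$, with $\|\psi_j\|^2=N$. Then the empirical law of colored rooted graphs
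\[
\frac1N\sum_{x\in V_N}\delta_{[\GG_N,\,x,\,(\omega,\psi_1,\dots,\psi_m)]}
\]
converges weakly, in probability, to the law of $[\GG,o,(\omega,Z_1,\dots,Z_m)]$. Here, given $(\GG,\omega)$, the $Z_j$ are independent centered Gaussian fields with covariance $\Im\cG_{xy}(E)/(\pi\varrho(E))$.
\end{thm}

\begin{thm}\label{t3}
Under the same assumptions, let $(\lambda_j)$ be the eigenvalues of $H_N$. For every $E\in\Sigma$, the point process $\sum_j\delta_{N\varrho(E)(\lambda_j-E)}$ converges in law to $\mathrm{Sine}_1$, the bulk GOE process of unit intensity.
\end{thm}

\subsection{Consequences}
Let $\phi=\psi_1/\sqrt N$. Since $\E Z_1(o)^2=1$, no mass is lost in Theorem~\ref{t2}. So for large $M$ and with probability close to one, the set where $M^{-1}\le N|\phi(x)|^2\le M$ contains nearly all the vertices and nearly all the mass. For $0<r\le1$, we get
\[
N^{r-1}\|\phi\|_{2r}^{2r}\longrightarrow\E|Z_1(o)|^{2r}\quad\text{in probability.}
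\]
For $r>1$, the ergodic scaling $N^{1-r}$ holds once an arbitrarily small part of the mass is discarded.

As an example, take any $(q+1)$-regular expanders with few short loops, and Cauchy disorder of scale $\epsilon$. The Lyapunov exponent criterion of \cite[Theorem 2.1 and Section 2.3]{AW} gives $\Im\cG_{oo}(E+i0)>0$ a.s.\ for almost every $E$ with
\[
\frac{E^2}{(q+1)^2}+\frac{\epsilon^2}{(q-1)^2}<1 .
\]
Our theorems apply at these energies. For small $\epsilon$ they include energies outside $[-2\sqrt q,2\sqrt q]$, another region asked about in \cite{AS}.

\begin{rem}
The lower bound in \textbf{(POT)} provides an exact martingale. It excludes the compactly supported laws of \cite{AS,O2}, although any compactly supported bounded density satisfies \textbf{(POT)} after mixing in an arbitrarily small Cauchy component. We do not obtain sup-norm bounds, or the untruncated norms $\|\phi\|_{2r}$ for $r>1$.
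\end{rem}

\begin{rem}
Some ingredients have precedents. The correspondence between Cauchy variables and uniform phases is classical, see \cite{Br}. A martingale interpolation for Cauchy potentials appears in \cite{Sab}. The work \cite{O3} on $\mathbb Z^d$ gradually exchanges damping for weak disorder, and follows the Laplacian given by the Ward identity. Section~\ref{s:gauss} uses the idea of low gradient complexity \cite{El}. Recovering a sine process from infinite Cauchy matrices goes back to \cite{BO} in the unitary case.
\end{rem}

\section{Proof of the main results}

We replace the potential by $-i$ on a sparse random set of \emph{open} sites. The Green function between open sites is then encoded by a unitary matrix $S$, which is a martingale as the true potential is restored. Theorem~\ref{t1} amounts to showing that the mass carried by the small entries of $S$ does not return to the diagonal. We show that small entries grow at a controlled speed, and that expansion forbids entries of intermediate size at most times. In Sections~\ref{s:qe}--\ref{s:goe} we deduce a form of quantum ergodicity that holds for all observables at once, then Gaussianity, and finally GOE statistics.

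The energy stays in a bounded interval. Constants $c,C$ may depend on this interval and on $\rho,D,\beta$. When a quantity indexed by a vertex $x$ is called tight, uniformly integrable or small in probability, $x$ is chosen uniformly at random. We set $0/0=0$.

\subsection{Open sites}
Let $\rho_0(v)=\pi^{-1}(1+v^2)^{-1}$ and fix $p_0>0$ with $\rho\ge2p_0\rho_0$. To generate $\omega$, mark each site with probability $p_0$. Use the density $\rho_0$ at marked sites and $(\rho-p_0\rho_0)/(1-p_0)$ elsewhere. Each marked site stays open for an independent exponential time of mean one. Let $T=T_t$ be the open set at time $t$, and put
\[
p=p_0e^{-t},\qquad n=|T|,\qquad\nb=pN,\qquad w=\omega1_{T^c}-i1_T,\qquad G(z)=(\cA+w-z)^{-1}.
\]
The $w_x$ are i.i.d. Let $\cF_t$ be the history of $w$. The inverse exists a.s.\ for each $z$ with $\Im z\ge0$, and satisfies the Ward identity $\Im G=G(\Im z+1_T)G^*$. By Cauchy's formula, $G(z)=\E[g(z)\mid\cF_t]$ when $\Im z>0$.

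For a set $B$ of sites, $G|_B=(w|_B-\Gamma_B)^{-1}$, where $\Gamma_B$ does not depend on $w|_B$ and $\Im\Gamma_B\ge0$. Also $G_{xy}^2=G_{yy}(G_{xx}-G^{(y)}_{xx})$, where $G^{(y)}$ has $y$ deleted. Integrating over one site therefore gives, for $K\ge1$,
\begin{equation}\label{apriori}
\begin{gathered}
\PP(|G_{xy}|>K)\le C/K,\qquad \E\Im G_{xx}\le C,\\
\E[\Im G_{xx};\ \Im G_{xx}>K]\le C\PP(\Im\Gamma_x<1/K).
\end{gathered}
\end{equation}
These bounds also hold for $g$, and after deleting vertices. In particular $\Gamma_B$ has polynomially decaying tails when $|B|$ is bounded.

A superscript $x$ means that $w_x$ is set to $-i$. By independence, for any functionals $X_x$,
\begin{equation}\label{palm}
\E\sum_{y\in T}X_y(w)=\nb\,\E\av{X_x(w^x)} .
\end{equation}
For instance, $\nb\E\av{\|G^x\delta_x\|^2}\le\E\Tr\Im G\le CN$. Since $G\delta_x=(1-(w_x+i)G_{xx})G^x\delta_x$,
\begin{equation}\label{life}
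p\,\|G(z)\delta_x\|^2\ \text{ is tight, uniformly in $N$, $p$ and $z$.}
\end{equation}

Now fix a real energy $E$. By the Ward identity, $S=1+2iG(E)|_T$ is symmetric and unitary. So $P_{ab}=|S_{ab}|^2$ is symmetric and stochastic. For every site $x$, open or not, put
\[
r_x(b)=P^x_{xb}\quad(b\in T\setminus\{x\}),\qquad\sigma_x=S^x_{xx},\qquad d_x=\sum_br_x(b)=1-|\sigma_x|^2 .
\]
These quantities do not depend on $w_x$. Closing $y\in T$ changes the remaining entries to
\begin{equation}\label{close}
S_{ab}+\xi S_{ay}S_{yb},\qquad\xi=\frac{\zeta_y}{1-\zeta_yS_{yy}},\qquad\zeta_y=\frac{\omega_y+i}{\omega_y-i}.
\end{equation}
Given $\cF_t$, the $\zeta_y$ are independent uniform phases. Hence $\E\xi=0$, $\E|\xi|^2=1/d_y$ and $|\xi|\le2/d_y$. Thus $\sigma_x$ is a martingale, and $\bar d(t)=\E\av d$ satisfies
\begin{equation}\label{dprime}
-\bar d\,'(t)=\E\Big\langle\sum_{y\in T\setminus\{x\}}\int\big|\sigma_x|_{w_y=v}-\sigma_x\big|^2\rho_0(v)\,dv\Big\rangle=\frac1\nb\E\sum_{y\in T}\frac{\|r_y\|_2^2}{d_y}.
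\end{equation}

\subsection{The role of expansion}
For small $\eps$, let $K(\eps)=\exp(C\log^2\eps)$ with $C$ large. Call an edge $\{x,x'\}$ \emph{$\eps$-good} if $x,x'\notin T$ and $\sum_b\min(r_x(b),r_{x'}(b))\ge1/K(\eps)$.

\begin{lem}\label{harnack}
If $p\le\eps^2$, then with probability at least $1-C\eps$, either $\av d\le2\eps$ or all but $C\eps N$ edges are $\eps$-good.
\end{lem}
\begin{proof}
Fix an edge $\{x,x'\}$. Let $J,J'$ be the sets of other neighbors of $x,x'$. Except with probability $Cp$, the sites $x,x'$ and those of $J$ are closed. Let $H^\circ$ be $\cA+w-E$ with $x,x'$ deleted, and $G^\circ$ its inverse. By the Schur complement formula,
\[
r_x(b)=\frac{4|(\omega_{x'}+\alpha')f_b-\gamma f'_b|^2}{|(\alpha-i)(\omega_{x'}+\alpha')-\gamma^2|^2},\qquad
r_{x'}(b)=\frac{4|(\omega_x+\alpha)f'_b-\gamma f_b|^2}{|(\alpha'-i)(\omega_x+\alpha)-\gamma^2|^2}.
\]
Here $f=G^\circ1_J$, $\ \alpha=-E-(1_J,f)$, the primed quantities use $J'$, and $\gamma=1-(1_J,f')$.

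We have $\gamma=\det(H^\circ-1_{J'}1_J^T)/\det H^\circ$. Divide both determinants by $\det H^\circ|_{J^c}$. The numerator becomes a multi-affine polynomial in $\omega|_J$ with top coefficient one. By induction on $|J|$, its modulus is below $k^{-|J|}$ with probability at most $C/k$. The denominator has polynomially decaying tails by \eqref{apriori}. So, outside probability $Ck^{-c}$, the numbers $|\alpha|,|\alpha'|,|\gamma|^{\pm1},|\omega_x|,|\omega_{x'}|$ are at most $k$. As $|\alpha-i|\ge1$, we may also assume that the first denominator above is at least $k^{-2}$. Then $r_x(b)\le Ck^4m_b^2$, where $m_b=\max(|f_b|,|f_b'|)$.

Consider the event $|(\omega_x+\alpha)f'_b-\gamma f_b|<k^{-4}m_b$, with $|\omega_x|\le k$. It is impossible if $|f_b'|<m_b/(4k^2)$. Otherwise its $\omega_x$-probability is at most $Ck^{-2}$. Since $r_x$ does not depend on $\omega_x$, Markov's inequality shows that $r_{x'}(b)\ge ck^{-16}r_x(b)$ on half the mass of $r_x$, outside probability $Ck^{-c}$.

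Take $\vartheta=\eps^C$. By symmetry and Markov's inequality, with probability $1-C\eps$ all but $\beta\eps N/4$ edges have closed endpoints and satisfy
\[
\sum_b\min(r_x(b),r_{x'}(b))\ge\vartheta\max(d_x,d_{x'}).
\]
Let $A_j=\{d\ge\eps\vartheta^j\}$. If $\av d>2\eps$, then $|A_0|\ge\eps N$. As long as $|A_j^c|\ge\eps N$, \textbf{(EXP)} gives $|A_{j+1}\setminus A_j|\ge c\min(|A_j|,|A_j^c|)$. Hence $|A_j^c|<\eps N$ for some $j\le C\log(1/\eps)$, which proves the lemma.
\end{proof}

Suppose the second alternative holds, and write $K=K(\eps)$. Let $u:V_N\to[0,1]$ satisfy $1-|u_x-u_{x'}|\ge1/(4K^2)$ on good edges. The elementary inequality $|u-u'|(1-|u-u'|)\le u(1-u)+u'(1-u')$ then bounds the gradient of $u$ on these edges, whose endpoints have $d\ge1/K$. By \textbf{(EXP)},
\begin{equation}\label{twophase}
\av u(1-\av u)\le C\big(K^3\av{d\,u(1-u)}+\eps\big).
\end{equation}

\subsection{Two estimates on the closing process}
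Fix $0<s\le1/3$ and let $\varphi_\lambda(r)=(re^\lambda)^s/(1+(re^\lambda)^s)$, a smooth indicator of $r>e^{-\lambda}$. Put
\[
h_x(\lambda)=\sum_br_x(b)\varphi_\lambda(r_x(b)),\qquad u_x=\frac{h_x}{d_x},\qquad e_x=d_xu_x(1-u_x),
\]
and $X_t(\lambda)=\nb^{-1}\sum_{y\in T}h_y(\lambda)$. The first estimate says that entries grow at a controlled speed.

\begin{lem}\label{speed}
Let $\lambda_t=\lambda_0-vt$, where $v=C/s$ with $C$ large. The drift of $X_t(\lambda_t)$ is at most $\nb^{-1}\sum_{y\in T}(3e^{-1/s}-e_y(\lambda_t))$. Moreover,
\[
\frac{d}{dt}\E\av{d-h(\lambda_t)}\ge-3e^{-1/s}-2e^{-s\lambda_t}.
\]
\end{lem}
\begin{proof}
Write $\chi(r)=r\varphi(r)$ and $\vartheta=e^{-1/s}$. Consider the closing of $y$, and abbreviate $r_a=r_y(a)$, $\varphi_a=\varphi(r_a)$, $d=d_y$. The Laplacian of $z\mapsto\chi(|z|^2)$ is at most $4(2\varphi-\varphi^2)(|z|^2)\le4$. Suppose it is at most $4k$ on the disc swept by \eqref{close} for $|\zeta_y|\le1$. Then $k|z|^2-\chi(|z|^2)$ is subharmonic there, so the mean of $\chi(P_{ab})$ increases by at most $k\,r_ar_b/d$.

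Call $(a,b,y)$ regular if $d\ge\vartheta$ and $P_{ab}\le\vartheta^{-2}\min(r_a,r_b)$. For the other triples we take $k=1$. Their total contribution is at most $\vartheta n+2\vartheta\sum P_{ab}P_{yb}=3\vartheta n$.

For a regular triple, $|z|^2\le10\vartheta^{-2}\min(r_a,r_b)$ on the disc. We have $\varphi(Ar)\le\varphi+(A^s-1)\varphi(1-\varphi)$ for $A\ge1$, and $(10\vartheta^{-2})^s\le C$. So we can take
\[
k=\varphi_a\varphi_b+C\varphi_a(1-\varphi_a)+C\varphi_b(1-\varphi_b).
\]
Since $\partial_\lambda\varphi=s\varphi(1-\varphi)$, the motion of $\lambda_t$ absorbs the last two terms. Removing the row and column of $y$ contributes $-2h_y$, and the normalization contributes $h_y$. As $e_y=h_y-h_y^2/d$, summing over $a\ne b$ bounds the drift by
\[
\frac1\nb\sum_{y\in T}\Big(3\vartheta-e_y-\frac1{d}\sum_ar_a^2\varphi_a^2\Big).
\]
For the second claim, combine this with \eqref{dprime} and $r(1-\varphi_\lambda(r)^2)\le2e^{-s\lambda}$.
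\end{proof}

The second estimate compares the closing process with the random walk $P$. Put
\[
\cL(S,\ell)=\sum_{a\ne b}P_{ab}1_{P_{ab}>\ell},\qquad R=\kappa(1-\theta P)^{-1},\qquad\theta=1-\kappa,\quad0<\kappa\le\tfrac12 .
\]

\begin{lem}\label{compare}
Fix $S$. Let $T'$ be a uniform subset of $T$ of size $\mu n\ge1$, and let $S'$ be obtained by closing $T\setminus T'$. For $M\ge2$ and $\ell,\ell_0,\ell_1\in(0,1]$,
\[
\frac{\E\cL(S',4e^M\ell_1)}{C\mu n}\le\frac\kappa\mu+\frac{\log(e/\mu)}M+\frac{\mu}{\kappa n}\sum_{a\ne b}\Big(R_{ab}-\frac{\kappa\ell_1}2\Big)_++\frac{\sqrt{\delta}+\ell_0^2/\ell_1}{\mu\kappa^{6}},
\]
where $\delta=\cL(S,\ell)/n+\mu^{-C\kappa^{-4}}\ell/\ell_0+\ell_0$.
\end{lem}
\begin{proof}
\emph{Step 1: damping.} Let $O=T\setminus T'$ and $Y_k=(S_{OO}\zeta)^{k-1}S_{OT'}$. The part of $S'$ of degree $k\ge1$ in $\zeta$ is $S_k=S_{T'O}\zeta Y_k$. Unitarity gives $\|Y_k\|_\HS^2=\|S_k\|_\HS^2+\|Y_{k+1}\|_\HS^2$ and, by telescoping, $\sum_kY_kY_k^*\le1_O$. Hence $\sum_kk\|S_k\|^2_\HS\le n$. By Parseval's identity, replacing $\zeta$ by $\sqrt\theta\zeta$ gives a matrix $S''$ with $\E\|S'-S''\|_\HS^2\le\kappa n$. So
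\[
\E\cL(S',4e^M\ell_1)\le4\kappa n+4\E\cL(S'',e^M\ell_1).
\]

We close the sites of $O$ with these damped phases, in uniformly random order. From now on, $S$, $P$ and $O$ refer to the current state. The matrix $S$ is a symmetric contraction. When $y$ is closed, write $r=(P_{yc})_{c\ne y}$. In \eqref{close} we now have
\[
\E\xi=0,\qquad|\xi|\le2/\kappa,\qquad\varsigma:=\E|\xi|^2=\frac\theta{1-\theta P_{yy}}\in\Big[\frac12,\frac1\kappa\Big],\qquad\varsigma\|r\|_1\le1 .
\]

\emph{Step 2: large entries stay rare.} The off-diagonal part of a row evolves by the linear rule $f_b\mapsto f_b+\xi f_yS_{yb}$. This rule does not increase $\E\|f\|_2^2$. When $j$ sites remain, $y$ is uniform among them, so it multiplies $\E\|f\|_4^4$ by at most $1+C\kappa^{-4}/j$. Split each initial row as $f+f'$, where $f$ holds the entries with $P_{ab}>\ell$. Since $|f+f'|^21_{|f+f'|^2>\ell_0}\le4|f|^2+16|f'|^4/\ell_0$, at every step
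\begin{equation}\label{rare}
\E\cL(S,\ell_0)\le C\delta n .
\end{equation}

\emph{Step 3: the induced walk.} For $a\in T'$ let $q_a=\sum_{k\ge1}(\theta1_OP)^k\delta_a$ and $\eta_a=\delta_a+q_a$. These are hitting probabilities, so $\sum_a\eta_a\le1$. Put
\[
Q=\sum_{k\ge0}Q^{(k)},\qquad Q^{(k)}=P(\theta1_OP)^k|_{T'} .
\]
Initially $Q\le2R/\kappa$ entrywise, and at the end $Q_{ab}=|S''_{ab}|^2$. Closing $y$ turns $P$ into $P'=P+\varsigma rr^T+\Delta$, where
\[
\Delta=2\Re(\xi B)+(|\xi|^2-\varsigma)rr^T,\qquad B_{cc'}=\bar S_{cc'}S_{cy}S_{yc'},\qquad\E\Delta=0 .
\]
The term $\varsigma rr^T$ resums the visits to $y$, so it changes neither $Q$ nor the $\eta_a$. By the resolvent identity, $Q_{ab}$ changes by
\[
(\eta_a,\Delta\eta_b)+(\eta_a,\Delta W\Delta\eta_b),\qquad W=(\theta^{-1}-P'|_{O\setminus y})^{-1},\quad\|W\|\le1/\kappa .
\]
Each of $B,\bar B,rr^T$ is a contraction multiplied on both sides by diagonal matrices of modulus $\sqrt r$. By Cauchy--Schwarz, the absolute values of the entries of $\Delta W\Delta$ thus sum to at most
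\begin{equation}\label{second}
C\kappa^{-4}\Big(\sum_{c,c'}r_cr_{c'}W_{cc'}^2\Big)^{1/2}\le C\kappa^{-5}\|r\|_2 .
\end{equation}

Let $\chi(0)=\chi'(0)=0$ and $\chi''(x)=x^{-1}1_{[\ell_1,e^M\ell_1]}(x)$. We follow $\sum_{a\ne b}\chi(Q_{ab})$. For $Q_{ab}+x\ge0$,
\[
\chi(Q_{ab}+x)-\chi(Q_{ab})-\chi'(Q_{ab})x\le\min\big(x^2/Q_{ab},\ x^2/\ell_1,\ M|x|\big).
\]
Call the right side the cost of $x$. Up to a constant, the cost of a sum of boundedly many terms is at most the sum of their costs. Split $q_a=q_a^-+q_a^+$ according to whether the first step from $a$ has $P_{ca}\le\ell_0$ or not. Then
\[
q_a^-\le\ell_0/\kappa,\qquad Z:=\sum_a\|q_a^+\|_1\le\min\big(|O|,\cL(S,\ell_0)/\kappa\big).
\]
We shall use $\varsigma(r,\eta_a)=q_a(y)$, $\ (r,q^+_a)\le2q_a^+(y)$, and, for $f,f'\ge0$,
\[
|(f,Bf')|^2\le\min\big\{(r,f^2)(r,f'^2),\ (f,Pf')(r,f)(r,f')\big\}.
\]
The pieces of $(\eta_a,\Delta\eta_b)$ have the following expected costs, summed over $a\neq b$.

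(i) The terms $\xi(\delta_a,B\eta_b)$ and $\xi(q_a,B\delta_b)$ cost at most $\sum_{a,b}r_aq_b(y)\le r(T')$ each. Here we used the bound $x^2/Q_{ab}$ and $(\delta_a,P\eta_b)\le Q_{ab}$.

(ii) The term $\xi(q_a^-,Bq_b^-)$ costs at most $C\kappa^{-3}\ell_0^2/\ell_1$.

(iii) The term from $rr^T$ is at most $C\kappa^{-2}q_a(y)q_b(y)$. Use $x^2/\ell_1$ on its part $q_a^-q_b^-$ and $M|x|$ on the rest. Summed also over $y\in O$, it costs at most $C\kappa^{-6}(|O|\ell_0^2/\ell_1+MZ)$.

(iv) There remain $\xi(q_a^+,Bq_b)$ and $\xi(q_a^-,Bq_b^+)$. Let $\hat Q=\sum_kkQ^{(k)}$. Both $(q_a,Pq_b)$ and $(q_a,q_b)$ are at most $\hat Q_{ab}$. Summed also over $y\in O$, the cost is at most
\[
\frac C\kappa\sum_{a,b}\frac{\hat Q_{ab}}{Q_{ab}}(q_a^+,q_b)\le\frac C\kappa\Big(Z\sum_{a,b}\frac{\hat Q_{ab}^3}{Q_{ab}^2}\Big)^{1/2}\le C\kappa^{-3}\sqrt{Z|O|}.
\]
The last step uses H\"older's inequality $\hat Q^3/Q^2\le\sum_kk^3Q^{(k)}$, and $\sum_{a,b}Q^{(k)}_{ab}\le\theta^k|O|$ for $k\ge1$.

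The term \eqref{second} adds at most $CM\kappa^{-5}\|r\|_2$. Averaging over $y\in O$, the mean increment of $\sum\chi(Q_{ab})$ is therefore at most
\[
C\E r(T')+CM\kappa^{-6}\Big(\ell_0^2/\ell_1+\sqrt{\ell_0}+\sqrt{\cL(S,\ell_0)/|O|}\Big).
\]
When $j$ sites remain, $T'$ is uniform among those other than $y$, so $\E r(T')\le\mu n/(j-1)$. Sum over all steps and use \eqref{rare}. To finish, note that $(M-1)x1_{x\ge e^M\ell_1}\le\chi(x)\le M(x-\ell_1)_+$, and that a given pair lies in $T'$ with probability at most $\mu^2$.
\end{proof}

\subsection{No entries of intermediate size}
The mean mass of the small entries is
\[
\mathfrak c(t,L)=\E\Big\langle\sum_br_x(b)1_{r_x(b)\le e^{-L}}\Big\rangle .
\]

\begin{prp}\label{double}
Let $L$ be large, $W=L/\log^3L$ and $\eps=\exp(-(\log L)^{1/10})$. Suppose that $p\le1/L$ and $\nb\ge e^{11L}$ at time $t_1$. Then there is $t\in I=[t_1+W,t_1+2W]$ with
\[
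\mathfrak c(t,2L)\ge\mathfrak c(t_1,L)-C\eps^{1/4}.
\]
\end{prp}
\begin{proof}
Set
\begin{gather*}
s=(\log L)^{-2},\qquad\eps'=\exp(-(\log L)^{1/3}),\qquad K=K(\eps),\\
M=\lceil K^4\rceil,\qquad\kappa=M^{-2},\qquad\mu=e^{-\tau}=\kappa/\sqrt\eps .
\end{gather*}
Then $\eps'$ is smaller than any fixed power of $\kappa$, $K(\eps')=L^{o(1)}$, and $vW=o(L)$. By Lemma~\ref{speed}, $\E\av{d-h(L/4)}\ge\mathfrak c(t_1,L)-\eps$ on $I$. Also $\E\av{d-h(3L)}\le\mathfrak c(t,2L)+\eps$. So it suffices to show that the event
\begin{equation}\label{inter}
\av{h(3L)-h(L/4)}\ge\eps^{1/4}
\end{equation}
has probability at most $C\eps$ when $t$ is uniform in $I$.

\emph{Step 1: most of the mass sits at one scale.} Let $\Phi_t=\int_0^{5L}X_t(\lambda-v(t-t_1))\,d\lambda$, so that $\E\Phi_t\le5L$. Lemma~\ref{speed} gives $\int_I\E\int_0^{4L}\av{e(\lambda)}\,d\lambda\,dt\le6L$. Discarding probability $C\eps$, we may assume that $\int_0^{4L}\av{e(\lambda)}\,d\lambda\le\eps^{-2}$, that $n/\nb\in[\frac12,2]$, and that the conclusion of Lemma~\ref{harnack} holds for both $\eps$ and $\eps'$. On \eqref{inter} the second alternative applies.

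On a good edge, the $b$ with $r_{x'}(b)\le2Kr_x(b)$ contribute at least $1/(2K)$ to the overlap. For these $b$ we have $\varphi_\lambda(r_x(b))+1-\varphi_\lambda(r_{x'}(b))\ge1/(2K)$. Hence $u_x+1-u_{x'}\ge1/(4K^2)$, and \eqref{twophase} applies to $u(\lambda)$ for every $\lambda$.

It follows that the increasing function $\av{u(\lambda)}$ on $[0,4L]$ lies in $(C\eps,1-C\eps)$ on an interval of length at most $K^3\eps^{-3}<M-1$. The corresponding length for $\eps'$ is less than $\sqrt L$. So on \eqref{inter} there is an integer $\lambda\in[L/5,3L]$ with
\begin{equation}\label{level}
\av{u(\lambda)}\le C\eps,\qquad\av{h(\lambda-\sqrt L)}\le C\eps',\qquad\av{h(\lambda+M)}\ge\eps^{1/4}/2 .
\end{equation}
Here and below, $\sqrt L$ is rounded up to an integer.

\emph{Step 2: open sites are a fair sample.} Let $x\notin T$, and extend $P$ to $T\cup\{x\}$ by $P_{xx}=1$. By \eqref{close}, $S=S^x|_T+z\,kk^T$, where $|z|\le2$ and $|k|^2=r_x/d_x$. Expanding the square and using Cauchy--Schwarz, we get $\|(P^x-P)f\|_1\le9(|k|^2,f)^{1/2}$ for $0\le f\le1_T$. Since $R^x-R=(\theta/\kappa)R^x(P^x-P)R$,
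\begin{equation}\label{sens}
\sum_{b\in T}\|(R^x-R)\delta_b\|_1\le\frac{9\sqrt n}\kappa,\qquad\sum_{b\in T}r_x(b)\|(R^x-R)\delta_b\|_1\le\frac{9\|r_x\|_2}\kappa .
\end{equation}
The first bound also holds for $P^x-P$.

For an integer $\lambda\in[0,4L]$, let $\ell_+=e^{-\lambda}/\kappa$ and $\ell_-=\kappa e^{-\lambda-5M}/8$. Let $[r]$ be the point of $[\ell_-,\ell_+]$ nearest to $r$. For $b\in T$, define $F_b=(\sqrt{[R_{ba}]}-\sqrt{\ell_-})_{a}\in\ell^2(V_N)$. The squared distance between two such vectors is at most the $\ell^1$ distance between the rows. Consider the bounded functionals
\[
h_x(\lambda),\qquad F_x^x,\qquad o_x=\sum_br_x(b)\|F^x_x-F^x_b\|^2,\qquad J_x=\sum_{a\ne x}(R^x_{xa}-4\ell_-)_+ .
\]
Each of them, say $Y_x$, is independent of $w_x$. By \eqref{sens}, $\sum_{y\in T}\|Y_y-Y_y^{x'}\|^2\le C\sqrt n/\kappa$ for every $x'$.

Let $z_x=p^{-1}1_{x\in T}-1$. For $x\ne x'$ we have $\E z_xz_{x'}(Y_x^{x'},Y_{x'})=0$. Hence $|\E z_xz_{x'}(Y_x,Y_{x'})|\le C\E\|Y_x-Y_x^{x'}\|$. With \eqref{palm}, this gives
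\[
\E\Big\|\frac1\nb\sum_{y\in T}Y_y-\av Y\Big\|^2\le C\kappa^{-1/2}\nb^{-1/4}.
\]
On $I$ we have $\nb\ge e^{10L}$. Discarding probability $\eps$, we may assume that all these $O(L)$ differences are at most $e^{-L}$. Let $\mathcal B_t\in\cF_t$ be what remains of the event \eqref{inter}. On $\mathcal B_t$, take $\lambda$ as in \eqref{level}.

\emph{Step 3: the random walk spreads.} We have $(1-P)R\le\kappa\,\mathrm{Id}$ entrywise. Pair each column of this inequality with the same column of $\log([R]/\ell_-)$. Since $4(\sqrt{[r]}-\sqrt{[r']})^2\le(r-r')\log([r]/[r'])$, we get $\sum_{y\in T}o_y\le C\kappa Mn$. Thus $\av o\le C/M$. Next, $\|\sum_{y\in T}F_y\|^2\le n/\ell_-$, so $\|\av{F_x^x}\|\le2e^{-L}$.

On a good edge, compare $F_x^x$ and $F_{x'}^{x'}$ with $F_b$, and average over $b$ in the overlap. By \eqref{sens},
\[
\|F_x^x-F_{x'}^{x'}\|^2\le CK\big(o_x+o_{x'}+\kappa^{-1}\|r_x\|_2+\kappa^{-1}\|r_{x'}\|_2\big).
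\]
By \eqref{level}, $\av{\|r\|_2}\le C\eps'$. Therefore \textbf{(EXP)} gives $\av{\|F_x^x\|^2}\le C\eps$.

For $a\ne x$ we have $R^x_{xa}=\theta(\kappa+\theta d_x)^{-1}\sum_br_x(b)R^x_{ba}$. The terms with $r_x(b)\le e^{-\lambda}$ contribute at most $\ell_+$ to each entry. The others have total mass at most $2u_x(\lambda)$. So $J_x\le4\|F_x^x\|^2+2u_x(\lambda)$, and $\sum_{y\in T}J_y\le C\eps n$.

\emph{Step 4: conclusion.} On $\mathcal B_t$, apply Lemma~\ref{compare} to $T'=T_{t+\tau}$ with
\[
\ell=e^{-\lambda+\sqrt L},\qquad\ell_0=e^{-2\lambda/3},\qquad\ell_1=e^{-\lambda-5M}.
\]
We condition on $|T'|$, which lies in $[\mu n/2,2\mu n]$ outside probability $e^{-c\mu n}$. We have $\delta\le C\eps'$, and all four terms in the lemma are $O(\sqrt\eps)$. Hence $\E[X_{t+\tau}(\lambda+3M)\mid\cF_t]\le C\sqrt\eps$, whereas $X_t(\lambda+M)\ge\eps^{1/4}/3$. Use this for thresholds in $[\lambda+M,\lambda+3M]$, and Lemma~\ref{speed} for the others. We obtain
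\[
\E\Phi_t-\E\Phi_{t+\tau}\ge cM\eps^{1/4}\PP(\mathcal B_t)-15L\tau e^{-1/s}.
\]
The integral of the left side over $I$ is at most $5L\tau$. So the average of $\PP(\mathcal B_t)$ over $I$ is at most $CL\tau/(WM\eps^{1/4})\le\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{t1}}
Fix $\delta>0$ and a large $L_0$. By \eqref{dprime}, $-\bar d\,'(t)\ge e^{-L_0}(\bar d(t)-\mathfrak c(t,L_0))$. So every time interval of length $e^{L_0}/\delta$ contains a time $t_0$ with $\mathfrak c(t_0,L_0)\ge\bar d(t_0)-\delta$. Choose one with $p_{t_0}\le\min(\delta,1/L_0)$ and $t_0\le t_*$, where $t_*$ does not depend on $N$ or $E$.

Define $t^*$ by $\nb=e^{11L_0}$, and assume that $N$ is so large that $t^*\ge t_*$. Put
\[
L(t)=L_0+\tfrac1{11}\min(t-t_0,\ t^*-t).
\]
Apply Proposition~\ref{double} at $t_j$ with $L=L(t_j)$ to obtain $t_{j+1}$, until $t^*$ is passed. We have $L(t_{j+1})\le2L(t_j)$, and only $O(k^3)$ steps have $L(t_j)\in[2^k,2^{k+1}]$. The total loss is at most $C\sum_{2^{k+1}\ge L_0}k^3e^{-ck^{1/10}}$, which is below $\delta$ for large $L_0$. Since $\bar d$ decreases and dominates $\mathfrak c$,
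\begin{equation}\label{frozen}
\E\av{|\sigma_x(t)-\sigma_x(t_*)|^2}=\bar d(t_*)-\bar d(t)\le2\delta\qquad(t_*\le t\le t^*).
\end{equation}

For $B=\{x,y\}$, open both sites and consider the block $\sigma_B=(\Gamma_B-i)(\Gamma_B+i)^{-1}$ of $S$. By \eqref{close}, the quadratic variation of its off-diagonal entry is bounded by those of its diagonal entries. The entry $\sigma_x^y$ is the $\rho_0$-average of $\sigma_x$ over $w_y$, and $\rho-p_0\rho_0\ge p_0\rho_0$. So \eqref{frozen} holds for $\sigma_B$ with error $C_{R_0}\delta$, on average over pairs within distance $R_0$.

The function $z\mapsto\sigma_B$ is bounded and holomorphic in the upper half-plane. By Poisson's formula, the estimate extends to complex $z$ with an additional error $C\Im z$. Since $\Gamma_B$ and $G|_B$ are tight, $G_{xy}(z)$ is nearly constant in probability for $t\in[t_*,t^*]$, provided $\delta$ and $\Im z$ are small.

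At time $t^*$, the matrix $g(z)-G(z)$ has trace norm at most $2n/\Im z$. So its entries within distance $R_0$ are small on average when $N\Im z\gg e^{11L_0}$. At time $t_*$, the resolvent identity and \eqref{life} show that $G_{xy}(z)-G_{xy}(z')$ is small in probability when $|z-z'|\ll p_{t_*}$. This proves the first assertion when $\Im z$ and $\Im z'$ are small, in which case $N$ is large. Otherwise it follows from the resolvent identity.

Now assume \textbf{(BS)}. For fixed $\eta>0$, the Combes--Thomas bound shows that $g_{xy}(E+i\eta)$ is a uniform limit of local functions. Letting $N\to\infty$ gives the continuity of $\cG$, and so $\Sigma$ is open. The argument above also gives the following fact. If $p\to0$, $\nb\to\infty$ and $z\to E$ with $\Im z\ge0$, then
\begin{equation}\label{local}
G_{xy}(z)-g_{xy}(E+i\eta)\to0\quad\text{in probability, as $N\to\infty$ and then $\eta\downarrow0$,}
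\end{equation}
for $\dist(x,y)\le R_0$.

By the law of large numbers for local functions, the empirical law of $d_x$ therefore converges to a deterministic law. It is the law of a variable that is positive exactly when $\Im\cG_{oo}(E)>0$. If $E\in\Sigma$, the second alternative of Lemma~\ref{harnack} holds for all small $\eps$, so this law has no atom at zero. \qed

\subsection{Quantum ergodicity for all observables}\label{s:qe}
From now on $E\in\Sigma$ is fixed, and $o(\cdot)$ and $O(\cdot)$ are meant in probability as $N\to\infty$. Suppose that $p\to0$ and $\nb\to\infty$, and let $Y=\Im G(z)$ with $z=E$ or $z=E+i/N$. By \eqref{local} and \eqref{apriori}, $1/d_x$ is tight and $Y_{xx}$ is uniformly integrable. The diagonal of $Y1_{pY>\Lambda}$ is at most $\min(Y_{xx},p\|G\delta_x\|^2/\Lambda)$. By \eqref{life},
\begin{equation}\label{ui}
\lim_{\Lambda\to\infty}\limsup_{N\to\infty}N^{-1}\E\Tr Y1_{pY>\Lambda}=0 .
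\end{equation}

By \eqref{frozen} we can choose $t=t_N$ with $p\asymp N^{-1/2}$ and $\bar d\,'(t)\to0$. Then $\E\sum_{a\ne b}P_{ab}^2=o(\nb)$. Let $U=\zeta S$, where $\zeta$ is the diagonal matrix of phases on $T$. Primes will refer to a later time, at which the density is $p'=\mu p$.

\begin{lem}\label{mix}
Let $A$ be an $\cF_t$-measurable matrix on $T$ with $\|A\|\le1$ and $\Tr A=0$. Put $A_\kappa=\kappa\sum_{k\ge0}\theta^kU^kAU^{*k}$. Then, uniformly in $A$,
\[
\lim_{\kappa\downarrow0}\limsup_{N\to\infty}\nb^{-1}\E\|A_\kappa\|_\HS^2=0 .
\]
\end{lem}
\begin{proof}
\emph{Step 1: $P$ has no sparse cut.} Let $B\subset T$ be $\cF_t$-measurable, with $\sum_{a\in B,b\notin B}P_{ab}=o(n)$. We claim that $B$ or $B^c=T\setminus B$ has size $o(n)$.

Closing $y\in B$ removes $r_y(B^c)$ from the cut and adds on average $r_y(B)r_y(B^c)/d_y$. The same holds with $B$ and $B^c$ exchanged, so the cut is a supermartingale. Each $y\in T$ lies in $T'$ with probability $\mu$, independently of $r'_y$. So for fixed $\mu$,
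\[
\sum_{y\in T}\min\big(r'_y(B),r'_y(B^c)\big)=o(n).
\]

Now condition only on the later configuration $w'$. The sites $x\notin T'$ belong to $T$ independently, with probabilities $\pi_x\in[cp(1+\omega_x^2)^{-1},Cp]$ when $\mu\le\frac12$. Let $f_x$ be $r_x'(B)$, $r'_x(B^c)$ or their minimum. Bernstein's inequality and a union bound over the $2^{|T'|}$ possible sets $B\cap T'$ give
\[
\Big|\sum_{y\in T\setminus T'}f_y-\sum_{x\notin T'}\pi_xf_x\Big|\le C\sqrt\mu\,\nb
\]
with probability tending to one.

Let $\mu\to0$ slowly. We get $\av{\min(r'(B),r'(B^c))}\to0$. Apply \eqref{twophase} to $u_x=r'_x(B)/d'_x$. Up to exchanging $B$ and $B^c$, it gives $\av{r'(B)}\to0$, and hence $\sum_{y\in T\setminus T'}r'_y(B)=o(n)$. The bound on the cut also gives $\sum_{y\in B}r'_y(B^c)=o(n)$. Thus $\sum_{y\in B}d'_y=o(n)$. Since $1/d'_y$ is tight, the claim follows from \eqref{palm}.

If $|a|\le1$ and $\sum a=0$, the Dirichlet energy of $Ra$ for $P$ is $O(\kappa n)$. Apply the claim to the level sets of its real and imaginary parts, using the co-area formula. For $\cF_t$-measurable $a$, this gives
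\begin{equation}\label{erg}
\lim_{\kappa\downarrow0}\limsup_{N\to\infty}\nb^{-1}\E\|Ra\|^2=0 .
\end{equation}

\emph{Step 2: the phases remove off-diagonal entries.} Fix $\kappa$. Let $F=(\bar\zeta-\sqrt\theta S)^{-1}=\sum_k\theta^{k/2}U^k\zeta$ and $\mathcal M(B)=\E_\zeta FBF^*$. Expanding in paths gives $\E_\zeta|(U^k)_{ab}|^4\le(2k)!\,(P^k)_{ab}^2$. Also $\sum_{a\ne b}(P^k)_{ab}^2\le k^2\sum_{a\ne b}P_{ab}^2$. Hence $\E\sum_{a\ne b}|F_{ab}|^4=o(\nb)$.

For $a\ne b$, the block of $F$ on $\{a,b\}$ is $\mathsf m=(\diag(\bar\zeta_a,\bar\zeta_b)-\Xi)^{-1}$, and the two columns of $F$ form a matrix $\mathsf W\mathsf m$. Here $\Xi$ and $\mathsf W$ do not depend on $\zeta_a,\zeta_b$, and $\|\Xi\|\le\sqrt\theta$, $\ |\Xi_{ab}|\le C|F_{ab}|$. The variables $\xi_c=(\bar\zeta_c-\Xi_{cc})^{-1}$, $c=a,b$, are conditionally independent and centered, and
\[
\mathsf m\delta_a=\xi_a\delta_a+\Xi_{ab}\xi_a\xi_b\delta_b+O_\kappa(|\Xi_{ab}|^2).
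\]
So the mean of $\mathsf m\delta_a\delta_b^T\mathsf m^*$ over $\zeta_a,\zeta_b$ is $O_\kappa(|\Xi_{ab}|^2)$. Therefore $\mathcal M(\delta_a\delta_b^T)=\E_\zeta FK^{ab}F^*$, where $K^{ab}$ is supported on $\{a,b\}$ and is $O_\kappa(|F_{ab}|^2)$. If $B$ has zero diagonal and bounded norm, Cauchy--Schwarz gives
\[
\|\mathcal M(B)\|_\HS\le C_\kappa\E_\zeta\Big(\sum_{a\ne b}|F_{ab}|^4\Big)^{1/2}=o(\sqrt n).
\]

For diagonal $B$ we have $\mathcal M(B)=B+\theta\mathcal M(SBS^*)$, and the diagonal of $SBS^*$ is $P$ applied to that of $B$. Iterating, with $a$ the diagonal of $SAS^*$, we get
\[
\E_\zeta A_\kappa=\kappa A+\kappa\theta\mathcal M(SAS^*)=\kappa A+\theta\diag(Ra)+o(\sqrt n)
\]
in Hilbert--Schmidt norm. The spectral theorem for $X\mapsto UXU^*$ gives $\|A_\kappa\|_\HS^2\le\Re\Tr A^*A_\kappa$. We conclude by \eqref{erg}.
\end{proof}

An \emph{observable} is a matrix $\mathfrak a$ on $V_N$ with $\|\mathfrak a\|\le1$ and $\mathfrak a_{xy}=0$ for $\dist(x,y)>R_0$. For a square matrix $B$, let $\|B\|_0$ be the average of $\min(1,s_j)$ over its singular values $s_j$. This quantity is subadditive. Put $\Phi=G(E)1_T$, so that $\Phi\Phi^*=\Im G(E)$.

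\begin{prp}\label{qe}
Fix $R_0$. If $\mu=\mu_N\to0$ slowly enough, then
\[
\sup_{\mathfrak a}\ \inf_{|c|\le1}\ \|p'\Phi'^*(\mathfrak a-c)\Phi'\|_0\to0\quad\text{in probability.}
\]
\end{prp}
\begin{proof}
\emph{Step 1: there are few distinguishable observables.} Let $\mathcal T$ be the set of closed sites with $|\omega_x|,|G_{xx}|\le\Lambda$. For distinct $x,y\in\mathcal T$, the rank-one formulas give $|G_{xy}|\le C_\Lambda|G^x_{xy}|$ and $|G^x_{yy}|\le C_\Lambda(1+|G^x_{xy}|^2)$. Hence
\[
|\sigma_x^y-\sigma_x|\ge\frac{2|G^x_{xy}|^2}{1+|G^x_{yy}|}\ge c_\Lambda\min(1,|G_{xy}|^2).
\]
With $Y=\Im G(E)$, the first formula in \eqref{dprime} now yields $p\sum_{x,y\in\mathcal T}Y_{xy}^4=o(N)$.

The linear map $\mathfrak a\mapsto p\Phi^*1_{\mathcal T}\mathfrak a1_{\mathcal T}\Phi$ has Gram matrix $(p^2Y_{xy}Y_{x'y'})$, indexed by pairs $(x,x')$ and $(y,y')$ in $\mathcal T$ at distance at most $R_0$. Its squared Hilbert--Schmidt norm is $o(p^3N)$. So for each $\eps>0$, the map has only $o(n)$ singular values above $\eps\sqrt p$. Put
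\[
\Phi_\Lambda=1_{\mathcal T}\Phi1_{p\Phi^*\Phi\le\Lambda},\qquad A(\mathfrak a)=p\Phi_\Lambda^*(\mathfrak a-c)\Phi_\Lambda,
\]
where $c=c(\mathfrak a)$ makes the trace vanish. Then $|c|\le1$ and $\|A(\mathfrak a)\|\le2\Lambda$. For each $\eps$, this $\cF_t$-measurable family has an $\eps\sqrt n$-net of size $e^{o(n)}$ in Hilbert--Schmidt norm.

\emph{Step 2: one observable.} We have $\Phi'=\Phi\mathsf M$, where $\mathsf M=(1-\mathsf C)^{-1}1_{T'}$ and $\mathsf C=1_{T\setminus T'}U$. Since $(1-U)\mathsf M=1_{T'}-\zeta S'$, its norm is at most $2$. Since $1_{T'}=1-\mathsf C\mathsf C^*$, the average of $\mathsf M\mathsf M^*$ over a common rotation of all phases is at most the identity. This rotation leaves $A_\kappa$ unchanged. So, for $A$ in the net,
\[
\frac1n\E_\zeta\|\mathsf M^*A\mathsf M\|_{\mathrm{tr}}\le\Big(\frac1n\E_\zeta\|A_\kappa\|_\HS^2\Big)^{1/2}+\frac{C\Lambda}\kappa\sqrt{\frac{n'}n}.
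\]
By Lemma~\ref{mix}, $\E_\zeta\|\mu\mathsf M^*A\mathsf M\|_0$ is small when $\mu$ is small and $N$ is large, uniformly over the net.

\emph{Step 3: all observables.} Changing one phase changes $\mathsf M$ by rank one, and so changes $\|\mu\mathsf M^*A\mathsf M\|_0$ by at most $2/n'$. By McDiarmid's inequality, a deviation of size $\eps$ has probability at most $2e^{-c\eps^2\mu^2n}$. For fixed $\mu$ we can therefore take a union bound over the net.

Outside a small fraction of directions, $\mathsf M$ has norm $O(\mu^{-1/2})$. So a fine enough net controls all the $A(\mathfrak a)$. Finally, $\E_\zeta\|(\Phi-\Phi_\Lambda)\mathsf M\|_\HS^2\le\|\Phi-\Phi_\Lambda\|_\HS^2$. For large $\Lambda$ this is a small multiple of $N$, by \eqref{ui} and the uniform integrability of $Y_{xx}$. This removes the truncation, and a diagonal argument in $\mu$ ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{t2}}\label{s:gauss}
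We work at the later time of Proposition~\ref{qe} and drop the primes. Fix $K$. We prove the theorem on the event that the $m$ eigenvalues lie within $K/N$ of $E$. Section~\ref{s:goe} uses only this version, and Theorem~\ref{t3} then shows that the event has probability close to one for large $K$. On this event,
\begin{equation}\label{weg}
\sum_{j\le m}\psi_j\psi_j^T\le(1+K^2)\Im g(E+i/N).
\end{equation}

For the true Hamiltonian, $\Im\Gamma_x(E+i\eta)/\eta$ decreases in $\eta$. By Theorem~\ref{t1}, $\Gamma_x(E+i/N)$ is therefore tight in the open upper half-plane. So $\Im g_{xx}(E+i/N)$ and $\psi_j(x)^2$ are uniformly integrable. The same holds for $|\omega_y+i|^2\Im g_{yy}(E+i/N)$ over $y\in T$. Indeed, given $\Gamma_y$, this variable has mean one and is at most $C|\Gamma_y+i|^2/\Im\Gamma_y$. Hence the entries of
\[
f_j=(\omega+i)\psi_j|_T
\]
have uniformly integrable squares.

\emph{Step 1: a subspace that contains the eigenfunctions.} The eigenvalue equation reads $\psi_j=-\Phi f_j+(\lambda_j-E)G\psi_j$. Restricting it to $T$ gives
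\[
\|(1-U)f_j\|\le2|\lambda_j-E|\,\|\Phi\|_\HS\|\psi_j\|=O(1).
\]
Let $\Omega=\{x:\|G\delta_x\|^2\le\sqrt{N/p}\}$ and $\Psi=1_\Omega\Phi$. By \eqref{life}, $|\Omega^c|=o(N)$. So $\|\psi_j+\Psi f_j\|^2$ and $\|\Phi-\Psi\|_\HS^2$ are $o(N)$.

Let $\Pi$ be the spectral projection of the real matrix $p\Psi\Psi^*$ on $[\Lambda^{-1},\Lambda]$. It is $\cF_t$-measurable, and for large $\Lambda$ its rank satisfies $c_\Lambda n\le r\le n$ with probability close to one. The part of $\psi_j$ below $\Lambda^{-1}$ has squared norm $O(N/\Lambda)$. The projection above $\Lambda$ has rank $O(n/\Lambda)$. So the part of $\psi_j$ in its range is controlled by the conditional expectation of \eqref{weg}, together with \eqref{ui} at $z=E+i/N$. Thus
\begin{equation}\label{shell}
N^{-1}\|\psi_j-\Pi\psi_j\|^2\to0\quad\text{as $N\to\infty$ and then $\Lambda\to\infty$.}
\end{equation}

We can write $\Pi=\sqrt p\,\Psi W$ with $\|W\|\le\sqrt\Lambda$. Proposition~\ref{qe} then gives
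\begin{equation}\label{qe2}
\sup_{\mathfrak a}\big\|\Pi\mathfrak a\Pi-r^{-1}\Tr(\mathfrak a\Pi)\,\Pi\big\|_\HS^2=o(r).
\end{equation}
By \eqref{ui}, the constant $c$ in that proposition is close to both $r^{-1}\Tr\mathfrak a\Pi$ and $\Tr(\mathfrak a\Im G)/\Tr\Im G$. Taking for $\mathfrak a$ a multiple of a matrix of signs, we get
\begin{equation}\label{cov}
\frac1N\sum_{\dist(x,y)\le R_0}\Big|\frac Nr\Pi_{xy}-\frac{\Im G_{xy}(E)}{\pi\varrho(E)}\Big|\to0 .
\end{equation}

\emph{Step 2: a fixed direction is exponentially unlikely.} Given $C_0$ and $\eps$, there is $\delta>0$ with the following property. For every $A_0$ there is $c>0$ such that, for each fixed $b\in\C^T$ with $\|b\|\le C_0\sqrt n$,
\begin{equation}\label{ld}
\PP_\zeta\big(\exists f\in\mathcal K:\ \|(1-U)f\|\le\delta\sqrt n,\ |(b,f)|\ge\eps n\big)\le e^{-cn},
\end{equation}
where $\mathcal K=\{f:\|f\|\le C_0\sqrt n,\ \|f\|_\infty\le A_0\}$. To see this, consider
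\[
\sup_{f\in\mathcal K}\big(n^{-1}|(b,f)|-C_0Bn^{-1/2}\|(1-U)f\|\big).
\]
It is at most $C_0n^{-1/2}\|1_{|1-U|\le1/B}\,b\|$, so by rotation invariance its mean is at most $C_0^2/\sqrt B$. It is $C_0BA_0n^{-1/2}$-Lipschitz in $\zeta$. Choose $B$ large and then $\delta$ small, and apply Gaussian concentration on the torus.

\emph{Step 3: Stein's equation.} Let $\mathcal X$ be the product of $m$ copies of the real range of $\Pi$. Let $\mathbf z$ be an independent centered Gaussian vector in $\mathcal X$ with covariance $(N/r)\mathrm{Id}$. For each $x$, take a weight $|b_x|\le1$ and bounded real vectors $k_x^1,\dots,k_x^m$ supported within distance $R_0/2$ of $x$, all $\cF_t$-measurable. For $\mathbf u\in\mathcal X$, write $\mathbf u_x=\sum_j(k_x^j,u_j)$. Assume that $\mathbf z_x$ has variance one whenever $b_x\ne0$. Fix $\alpha\in\R$, and define
\begin{align*}
c_{jl}(\mathbf u)&=r^{-1}\sum_xb_xe^{i\alpha\mathbf u_x}(k_x^j,\Pi k_x^l),\\
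\mathfrak m_j(\mathbf u)&=\Pi\sum_xb_xe^{i\alpha\mathbf u_x}k_x^j-i\alpha\sum_lc_{jl}(\mathbf u)u_l .
\end{align*}
Note that $\sum_jc_{jj}=\av{b_xe^{i\alpha\mathbf u_x}}$.

The Jacobian of $\mathfrak m$ consists of blocks of the form appearing in \eqref{qe2}, and a term of bounded rank and norm $O(\|\mathbf u\|/\sqrt N)$. Take $\mathbf u=(\Pi\psi_j)_j$ and $\mathbf y=\mathbf u+\sigma\mathbf z$, with $\sigma$ fixed. By the Gaussian Poincar\'e inequality, $\mathfrak m(\mathbf y)$ is within $o(\sqrt N)$ of its mean over $\mathbf z$. Gaussian integration shows that this mean is $e^{-\alpha^2\sigma^2/2}\mathfrak m(\mathbf u)+O(\sqrt N/r)$. Hence
\begin{equation}\label{recover}
\mathfrak m(\mathbf u)=e^{\alpha^2\sigma^2/2}\mathfrak m(\mathbf y)+o(\sqrt N).
\end{equation}
So $\mathfrak m(\mathbf u)$ can be recovered from an arbitrarily noisy copy of $\mathbf u$. The left side has norm at most $C\sqrt N$, with $C$ independent of $\sigma$.

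Apply \eqref{ld} to $b=p\Psi^*e^{\alpha^2\sigma^2/2}\mathfrak m_j(\mathbf y)$, replaced by zero if its norm exceeds $C_0\sqrt n$. For large $C_0$ and $A_0$, a truncation of $f_j$ is an admissible $f$ with probability close to one. The vector $\mathbf y$ depends on $\zeta$. However, its conditional density with respect to the law of $\sigma\mathbf z$ is at most $e^{Cn/\sigma^2}$ with probability tending to one. The bound in \eqref{ld} therefore becomes $e^{Cn/\sigma^2-cn}+o(1)$, which tends to zero if $\sigma$ is chosen large at the end. By \eqref{recover}, $(\mathfrak m_j(\mathbf u),\psi_j)=o(N)$.

Sum over $j$, and use \eqref{shell} and the orthogonality of the $\psi_j$. Up to errors that vanish as $N\to\infty$ and then $\Lambda\to\infty$,
\[
\partial_\alpha\av{b_xe^{i\alpha\mathbf u_x}}=-\alpha\av{b_xe^{i\alpha\mathbf u_x}},\qquad\text{so}\qquad\av{b_xe^{i\alpha\mathbf u_x}}=e^{-\alpha^2/2}\av b .
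\]

Now take any linear combination of the values of $\psi_1,\dots,\psi_m$ near $x$. Where its variance under $\mathbf z$ is bounded below, normalize it. We have shown that it is then asymptotically standard Gaussian, and independent of that variance and of the graph and potential near $x$. The latter are $\cF_t$-measurable for all but $o(N)$ sites. The variance is identified by \eqref{cov} and \eqref{local}. Where the variance is small, the combination is small by the conditional expectation of \eqref{weg}. The Cram\'er--Wold device completes the proof. \qed

\subsection{Proof of Theorem~\ref{t3}}\label{s:goe}
Order the points $\xi_j=N\varrho(E)(\lambda_j-E)$ by increasing modulus. By \eqref{apriori}, their intensity is bounded. Sample independent uniform vertices $x_1,x_2,\dots$. Pass to a subsequence along which the following converge jointly in law: the $\xi_j\in[-\infty,\infty]$, the colored neighborhoods of the $x_l$, and the matrices $g(E)|_B$ and $\Gamma_B(E)$ for each $B=\{x_1,\dots,x_m\}$. In the limit, $\sum_j\xi_j^{-2}<\infty$.

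Fix $m$. Let $\mathsf g=(\omega_B-\Gamma_B)^{-1}$ be the limit of $g(E)|_B$. Let $\gamma=(\omega_B-\Gamma)^{-1}$ be the diagonal matrix of the values $\cG_{oo}(E)$ in the $m$ limiting rooted graphs. The pair $(\Gamma_B,\Gamma)$ is independent of $\omega_B$. Put
\[
\mathsf K=(\Im\gamma)^{-1/2}(\mathsf g-\Re\gamma)(\Im\gamma)^{-1/2}.
\]

Expand $g(E)-\Re g(E+iK/N)$ in eigenfunctions. The terms with $|\lambda_j-E|>K'/N$ are bounded by $(K/K')\Im g(E+iK/N)$. As $K\to\infty$, the matrix $g(E+iK/N)|_B$ approaches $\gamma$, by Theorem~\ref{t1} on the diagonal and by the Ward identity off it. So the result of Section~\ref{s:gauss} gives
\begin{equation}\label{K}
\pi\mathsf K=\lim_{K\to\infty}\sum_j\frac{K^2\,v_jv_j^T}{\xi_j(\xi_j^2+K^2)}=c_\xi+\sum_j\frac{v_jv_j^T-1}{\xi_j}.
\end{equation}
Here the $v_j$ are independent standard Gaussian vectors in $\R^m$, and $(v_j)$, $(\xi_j)$ and $(\omega_B,\Gamma)$ are independent. The scalar $c_\xi$ depends only on $(\xi_j)$.

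Hence the symmetric unitary matrix $\mathsf S=(\mathsf K-i)(\mathsf K+i)^{-1}$ is independent of $(\omega_B,\Gamma)$, and its law is invariant under orthogonal conjugation. On the other hand, a direct computation gives
\[
\mathsf S=\Theta\,(\Im\Gamma)^{-1/2}(\Gamma_B-\Gamma)(\Gamma_B-\bar\Gamma)^{-1}(\Im\Gamma)^{1/2}\,\Theta,\qquad\Theta=\gamma/|\gamma| .
\]
Given $\Gamma$, the middle factor is independent of $\omega_B$, while $\Theta$ covers an open subset of the torus as $\omega_B$ varies. So the closed group of diagonal unitaries $\Theta_0$ for which $\Theta_0\mathsf S\Theta_0$ has the law of $\mathsf S$ has positive measure, and is the whole torus. The torus and $O(m)$ generate $U(m)$. Thus the law of $\mathsf S$ is invariant under $\mathsf S\mapsto W\mathsf SW^T$ for every unitary $W$. This characterizes the circular orthogonal ensemble.

The eigenvalues of $\mathsf K$ are therefore $-\cot(\theta_l/2)$, where $\theta_l\in(-\pi,\pi]$ are the eigenangles of this ensemble. It is classical that $\{m\theta_l/2\pi\}$ converges to $\mathrm{Sine}_1$ as $m\to\infty$ \cite{Mehta}. So the reciprocals of the eigenvalues of $\pi\mathsf K/m$ converge to $\mathrm{Sine}_1$.

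Now divide \eqref{K} by $m$. The terms with $j>J$ have conditional mean square Hilbert--Schmidt norm at most $2\sum_{j>J}\xi_j^{-2}$. The vectors $v_j/\sqrt m$, $j\le J$, become orthonormal as $m\to\infty$. So, away from zero, the eigenvalues of $\pi\mathsf K/m$ converge to the numbers $1/\xi_j$. Hence the finite points $\xi_j$ form a $\mathrm{Sine}_1$ process. Every subsequence has the same limit, which proves the theorem. \qed

\end{document}
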